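# Annihilation and generation of pulses in the FitzHugh–Nagumo equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the cubic FitzHugh–Nagumo equations with small ε, we prove that two colliding fast pulses annihilate, whatever their initial separation. We also prove that a super-threshold stimulus converges exponentially to exactly two diverging pulses. Both results rest on a description of large solutions that is uniform in time. It is obtained from slowly moving front-like barriers, of the kind Courdurier and Paduro used to prove propagation failure.

## 1. Introduction

Fix $0<a<1/2$ and $0<\gamma<4$, and consider
$$u_t=u_{xx}+f(u)-w,\qquad w_t=\varepsilon(u-\gamma w),\qquad f(u)=u(1-u)(u-a), \tag{1}$$
on $\mathbb R$, with bounded uniformly continuous data. We write $\|\cdot\|$ for the supremum norm.

### Previous results

For small $\varepsilon$, system (1) has a *fast pulse* $P(x-c_\varepsilon t)$ [C, H, JKL]. It is stable in an $\varepsilon$-dependent neighbourhood [E, J, Y].

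Annihilation in head-on collisions is a basic property of nerve impulses, and is routinely seen in simulations of (1). The best rigorous results are those of Scheel and Wright [SW, W], who control two pulses while they are far apart. Pauthier, Rademacher and Ulbrich [PRU] treat collisions in a scalar model, and state that to their knowledge "there are no analytical results for collisions of excitation pulses in higher order equations or systems of PDE". Annihilation is understood in free boundary problems obtained at $\varepsilon=0$ [CG, CNW]. Singular limit theorems such as [SS] are local in time.

The threshold problem is in a similar state. Small stimuli decay [RS]. Terman [T] proved that large stimuli do not decay when $f$ is replaced by McKean's piecewise linear function. I know of no proof that a stimulus converges to pulses of (1).

### New results

**Theorem 1 (annihilation).** For each $k\ge1$ there are $C,\delta>0$ such that the following holds for $0<\varepsilon<\delta$. Let $x_1<\dots<x_{2k}$, and let $e_i=\pm1$ have nonnegative partial sums and total sum $0$. If $k\ge2$, assume $x_{i+1}-x_i\ge1/(\delta\varepsilon)$. If
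$$\Big\|(u,w)(0)-\sum_i P\big(e_i(\cdot-x_i)\big)\Big\|\le\delta,$$
then for all $t\ge0$
$$\|(u,w)(t)\|\le C\exp\Big(-\tfrac{\varepsilon\gamma}{2}\big(t-C(x_{2k}-x_1)\big)\Big).$$

The case $k=1$ is the head-on collision. The separation is then arbitrary, and the allowed perturbation is independent of $\varepsilon$.

**Theorem 2 (all-or-none law).** Let $u^0$ be bounded and uniformly continuous, with $\limsup_{|x|\to\infty}u^0<a$. Let $v$ solve $v_t=v_{xx}+f(v)$ with $v(0)=u^0$. There is $\delta>0$ such that the following holds if $0<\varepsilon<\delta$ and $\|(u,w)(0)-(u^0,0)\|\le\delta$.

(a) If $v(t)\to0$ uniformly, then $\|(u,w)(t)\|\to0$ exponentially.

(b) If $v(t)\to1$ locally uniformly, then there are $\xi_\pm\in\mathbb R$ such that
$$\|(u,w)(t)-P(x-c_\varepsilon t-\xi_+)-P(-x-c_\varepsilon t-\xi_-)\|\to0\quad\text{exponentially.}$$

Case (b) includes every compactly supported $u^0\ge0$ that exceeds a fixed level above $a$ on a long enough interval [FM]. Stimuli exactly on the scalar threshold are not treated.

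### Method

Courdurier and Paduro [CP] stop pulses with monotone front-like barriers. These start at a small level, climb along an ODE orbit, and are cut off at the top. For $a>1/2$ the potential has a favourable sign, and such barriers can move arbitrarily slowly.

Here $a<1/2$, so a slow barrier cannot stop a pulse. However, a part of the medium that has not yet switched branches stays in the range where the potential does have the favourable sign (Lemma 2). Slow barriers exist there, so the wave outruns all its precursors and errors cannot accumulate. In Section 5 we also use the observation of [CP] that $w$ is smaller than $u$ by a factor $\varepsilon$ in an exponential tail.

The idea of outrunning precursors appears for scalar equations in [Z]. Lipschitz arrival times are used for the limit problem in [CNW].

## 2. Notation and known facts

Let $p_0<p_1$ be the critical points of $f$. Put $J_0=(-\infty,p_0]$, $J_1=[p_1,\infty)$ and
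$$u_I=\tfrac{1+a}3,\qquad w_B=2f(u_I),\qquad w_F=f(p_1).$$
Then $f(p_0)<0<w_B<w_F$. For $\bar w\in[f(p_0),w_F]$, let $h_0\le h_{\rm mid}\le h_1$ be the roots of $f=\bar w$. In the equation
$$V_t=V_{xx}+f(V)-\bar w, \tag{2}$$
the state $h_1$ invades $h_0$ with speed $c(\bar w)=(1+a-3h_{\rm mid})/\sqrt2$. We have $c'<0$, $|c|<1$, and $c_*:=c(0)=-c(w_B)>0$. Extend $c$ to $\mathbb R$ by constants.

For any integer $j$, read $h_j,p_j,J_j$ modulo 2, and set
$$c_j=(-1)^jc,\qquad g_j(w)=h_j(w)-\gamma w.$$
Both $g_j$ are decreasing, $g_0(0)=0$, and $g_1>0$ on $[0,w_F]$. The symmetry $(V,\bar w)\mapsto(2u_I-V,w_B-\bar w)$ of (2) exchanges the parities.

In the *slow variables* $(\varepsilon x,\varepsilon t)$, system (1) reads
$$\varepsilon u_t=\varepsilon^2u_{xx}+f(u)-w,\qquad w_t=u-\gamma w. \tag{3}$$
For large $M$, the constants $\pm(M,M/\gamma)$ form a coupled barrier [RS, CP]. So throughout, $|u|\le M$ and $|w|\le M/\gamma$, and $|w_t|\le2M$ in (3).

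For solutions of (3) with $\varepsilon=\varepsilon_n\to0$, a *fast limit* at $(x_n,t_n)$ is a subsequential limit of $u(x_n+\varepsilon x,t_n+\varepsilon t)$. If $t_n/\varepsilon\to\infty$ and the rescaled $w$ tends to a constant $\bar w$, the limit is an entire solution of (2). The convergence is in $C^1_{\rm loc}$, by parabolic estimates for $u$ and $u_t$.

We use two elementary facts.

**(E1)** Let $v_1,v_2$, both bounded by $M$, be a subsolution and a supersolution of $v_t=v_{xx}+f(v)-\psi(x,t)$ for $|x|\le\rho$, with $v_1\le v_2$ at $t=0$. Since $f'\le1$, we have $v_1-v_2\le4Me^{2t-\rho}\cosh x$.

**(E2)** By comparison with the ODE, a bounded entire solution of (2) lies in $[h_0,h_1]$. If it takes values in $J_j$ and $h_j\ne p_j$, it equals $h_j$.

### The fast pulse

Let $\phi_1(t-x/c_*)$ and $\phi_2(t-x/c_*)$ be the fronts of (2) for $\bar w=0$ and $\bar w=w_B$, with $\phi_i(0)=u_I$. Let $\Theta$ be the continuous function that vanishes on $(-\infty,0]$, solves $\Theta'=g_1(\Theta)$ until it reaches $w_B$ at a time $\tau_B$, and solves $\Theta'=g_0(\Theta)$ afterwards.

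A uniformly bounded sequence of entire solutions of (1), with $\varepsilon_n\to0$, is *pulse-like* if $\{u=u_I\}$ consists of two $C^1$ graphs $T(x)<S(x)$ and the following hold along all sequences $(x_n,t_n)$.

- **(P1)** $\varepsilon(S-T)\to\tau_B$ and $w-\Theta(\varepsilon(t-T))\to0$.
- **(P2)** $u(x_n+x,T(x_n)+t)\to\phi_1(t-x/c_*)$ and $u(x_n+x,S(x_n)+t)\to\phi_2(t-x/c_*)$ in $C^1_{\rm loc}$.
- **(P3)** If $|t-T|,|t-S|\to\infty$, then $u-h_j(w)\to0$, where $j=1$ between the graphs and $j=0$ elsewhere.

Write $P(x-c_\varepsilon t)=(U,W)(t-x/c_\varepsilon)$. We use two known results.

**(F1)** [C, H, JKL, CRS] The pulse tends to $0$ at both ends, $c_\varepsilon\to c_*$, and its orbit converges to the singular orbit formed by $\phi_1$, the branch $h_1$, $\phi_2$ and the branch $h_0$. Thus the fast pulses are pulse-like. We normalize them by $T=x/c_\varepsilon$ and write $S=T+\tau$.

**(F2)** [E, J, Y, CRS] For each small $\varepsilon$ there are $C,b>0$ with the following property. If $d=\|(u,w)(0)-P\|$ is small, then $\|(u,w)(t)-P(\cdot-c_\varepsilon t-\xi)\|\le Cde^{-bt}$ for some $|\xi|\le Cd$.

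## 3. Three lemmas

For a solution of (3), call $(y,s)$ a *seed* for phase $j+1$ if $u(\cdot,s)\in J_{j+1}$ on $[y-\varepsilon\ell,y+\varepsilon\ell]$. The length $\ell$ comes from the next lemma.

**Lemma 1 (seeds spread).** Let $0<\kappa'<\kappa<\max c$. There are $\ell,L$ such that, for each $d>0$ and all small $\varepsilon$, the following holds. If $(y,s)$ is a seed for phase $j+1$ and $c_j(w)\ge\kappa$ within distance $d$ of it, then every $(x,t)$ with
$$\varepsilon L+|x-y|/\kappa'\le t-s\le d/2$$
is a seed.

*Proof.* By symmetry take $j$ even. The hypothesis says $w\le\bar w$, where $c(\bar w)=\kappa$. Let $V$ solve (2) with data $p_1$ on $[-\ell,\ell]$ and $-M$ elsewhere. Since $p_1>h_{\rm mid}$, for large $\ell$ we have $V\to h_1>p_1$ uniformly on $|x|\le\kappa''t$, for each $\kappa''<\kappa$ [FM].

Choose $L$ so that $V>p_1$ for $|x|\le\ell+\kappa'L$ and $L\le t\le2L$. By (E1), $(y+\varepsilon x,s+\varepsilon t)$ is a seed whenever $|x|\le\kappa'L$ and $L\le t\le2L$. Iterate. ∎

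**Lemma 2 (slow barriers).** Let $V$ be a bounded entire solution of (2), with $h_j(\bar w)\ne p_j$. Suppose $V\in J_j$ in a cone $\{t<-B|x|\}$, and that either

(a) $c_j(\bar w)<1/B$, or

(b) $c_j(\bar w)>0$ and $V(t)$ does not converge locally uniformly to $h_{j+1}$ as $t\to\infty$.

Then $V\equiv h_j$.

*Proof.* Take $j$ even and suppose $V\not\equiv h_0$. Then $h_0<V\le h_1$. By (E2), $V\to h_0$ in $C^1$ as the distance to the complement of the cone tends to infinity. Put $G(v)=\int_{h_0}^v(f-\bar w)$ and $\beta=\sup V$.

*In case (b), $G\le0$ on $[h_0,\beta]$.* Suppose that $\frac12V_x^2+G(V)\in(0,G(h_1))$ at some point $(x_0,t_0)$. Let $q$ be the steady state with the same value and slope at $x_0$. It is a single bump above $h_0$ on a compact interval $I$, and meets $h_0$ transversally at both ends.

We have $V-q>0$ on $\partial I$. For very negative $t$, the function $V-q$ has exactly two zeros in $I$. The number of zeros is nonincreasing and drops at each multiple zero [A], and there is a multiple zero at $t_0$. A single remaining zero would again be multiple. Hence $V>q$ on $I$ for $t>t_0$. This implies $V\to h_1$ locally uniformly [AW1], contrary to (b).

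So the continuous function $\frac12V_x^2+G(V)$ omits the interval $(0,G(h_1))$. It tends to $0$ deep in the cone, so it is nonpositive everywhere. This proves the claim.

*The barrier.* Choose $s\in(0,1/B)$, with $s>c(\bar w)$ in case (a). Consider the increasing unstable orbit of the saddle $(h_0,0)$ for
$$\Psi''=s\Psi'-f(\Psi)+\bar w.$$
Along it, $\frac12\Psi'^2+G(\Psi)$ increases from $0$. So if $G\le0$ on $[h_0,\beta]$, the orbit crosses $\beta$ with positive slope. This covers case (b), and case (a) when $c(\bar w)\le0$. If $0<c(\bar w)<s$, the orbit lies strictly above that of the front in the phase plane, and crosses $h_1$ with positive slope.

For small $\eta>0$, the solution with $\Psi(0)=h_0+\eta$ and $\Psi'(0)=0$ follows this orbit. It therefore increases on an interval $[0,\xi]$ with $\Psi(\xi)>\beta$. Extend it by $h_0+\eta$ to the left.

Fix $(x_0,t_0)$ and put $r=|x|-|x_0|-1+s(t-t_0)$. Then $\Psi(r)$ is a supersolution of (2) in $\{t\le t_0,\ r\le\xi\}$, and it exceeds $V$ where $r=\xi$. Since $s<1/B$, this region lies deep inside the cone at very negative times, so $V\le\Psi(r)$ at those times. Comparison gives $V(x_0,t_0)\le h_0+\eta$. Letting $\eta\to0$ gives a contradiction. ∎

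**Lemma 3 (tracking).** Let $J\subset J_j$ be a half-line on which $f'\le-\nu<0$, and let $\varepsilon\gamma\le\nu/2$. Suppose a solution of (3) has $u\in J$ on $[x_0-\rho,x_0+\rho]\times[t_0,t_1]$. Let $\hat\omega'=g_j(\hat\omega)$ with $h_j(\hat\omega)\in J$ on $[t_0,t_1]$. Put $\vartheta=e^{-\sqrt\nu\rho/(2\varepsilon)}$. Then, with $C=C(M,\nu)$, at $(x_0,t)$ for $t\in[t_0,t_1]$:

(a) $|w-\hat\omega|\le C\big(\sup_{|x-x_0|\le\rho}|w(x,t_0)-\hat\omega(t_0)|+\sqrt\varepsilon+\vartheta\big)$;

(b) if $\hat\omega\equiv0$, then $|u|+|w|\le C(e^{-\gamma(t-t_0)/2}+\vartheta)$.

*Proof.* The differences $z=u-h_j(\hat\omega)$ and $y=w-\hat\omega$ satisfy
$$\varepsilon z_t=\varepsilon^2z_{xx}+bz-y+O(\varepsilon),\qquad y_t=z-\gamma y,$$
where $b$ is bounded and $b\le-\nu$ in the box. Let $\chi=\varepsilon^{-1}\operatorname{sech}(\sqrt\nu(x-x_0)/\varepsilon)$, so that $\varepsilon^2\chi''\le\nu\chi$. For $\mathcal E=\int\chi(\varepsilon z^2+y^2)\,dx$ the cross terms cancel, and
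$$\mathcal E'\le-\int\chi(\nu z^2+2\gamma y^2)+C(\varepsilon+\vartheta^2)\le-2\gamma\mathcal E+C(\varepsilon+\vartheta^2).$$
Kato's inequality gives
$$\varepsilon|z|_t\le\varepsilon^2|z|_{xx}-\nu|z|+|y|+C\varepsilon+C\mathbf 1_{|x-x_0|>\rho}.$$
Duhamel's formula and the Cauchy–Schwarz inequality with weight $\chi$ then yield
$$|z(x_0,t)|\le C\Big(e^{-\nu(t-t_0)/\varepsilon}+\varepsilon+\vartheta+\int_0^{(t-t_0)/\varepsilon}s^{-1/4}e^{-3\nu s/4}\,\mathcal E(t-\varepsilon s)^{1/2}ds\Big).$$
Integrating $y_t=z-\gamma y$ gives (a). If $\hat\omega\equiv0$, the $O(\varepsilon)$ forcing is absent, and the same inequalities give (b). ∎

## 4. Global structure of solutions

This section uses the slow variables.

Let $m\ge0$ be even and $K\ge1$. An *$(m,K)$-pattern* consists of a $K$-Lipschitz function $\omega:\mathbb R\to[0,w_F-1/K]$ and closed sets
$$\mathbb R=A_0\supset A_1\supset\dots\supset A_{m+1}=\emptyset,$$
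with $A_{m-1}\ne\emptyset$ if $m>0$, and with $c_{j-1}(\omega)\ge1/K$ on $\partial A_j$. Its *height* is $H(x)=\max\{j:x\in A_j\}$. The last condition says that every interface moves towards lower height. It implies that $A_{j+1}$ is at a uniformly positive distance from $\mathbb R\setminus A_j$.

Initial data are *$\delta$-close* to the pattern if:

- $\|u(0)\|\le K$ and $\|w(0)-\omega\|\le\delta$;
- $|u(0)-h_H(\omega)|\le\delta$ at distance at least $\delta$ from $\bigcup_j\partial A_j$;
- each $z\in\partial A_j$ is within $\delta$ of the centre of an interval of length $\varepsilon/\delta$ on which $|u(0)-h_j(\omega(z))|\le\delta$.

**Theorem 3.** Let $\delta_n\to0$ and $\varepsilon_n\le\delta_n^2$. Consider solutions of (3) whose data are $\delta_n$-close to $(m,K)$-patterns, which may depend on $n$. For large $n$ there are functions
$$0=T_0\le T_1\le\dots\le T_m<T_{m+1}=\infty$$
with $T_j=0$ on $A_j$, and a function $\Omega(x,t)\in[0,w_F]$ with
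$$\Omega(\cdot,0)=\omega,\qquad \Omega_t=g_j(\Omega)\ \text{ for }T_j<t<T_{j+1}.$$
The functions $T_1,\dots,T_m,\Omega$ are Lipschitz, with constants depending only on $m,K$. Moreover:

(i) $w-\Omega\to0$ uniformly on $\mathbb R\times[0,\infty)$.

(ii) For each $\sigma>0$, $u-h_j(\Omega)\to0$ uniformly on $\{T_j+\sigma\le t\le T_{j+1}-\sigma\}$.

(iii) Outside $A_j$, both $c_{j-1}(\Omega(x,T_j(x)))$ and $T_{j+1}-T_j$ exceed a positive constant, for $1\le j\le m$.

(iv) Let $1\le j\le m$. Suppose $T_j(x_n)$ stays away from $0$ and, if $j$ is even, $\Omega(x_n,T_j(x_n))$ stays away from $w_F$. If $N_n\to\infty$ and $\varepsilon N_n\to0$, then $u-h_{j-1}(\Omega)\to0$ at $(x_n,T_j(x_n)-\varepsilon N_n)$, and $u-h_j(\Omega)\to0$ at $(x_n,T_j(x_n)+\varepsilon N_n)$.

*Proof.* We pass to subsequences freely and use induction on $j$. Suppose that $T=T_j$ has been constructed, that $\Omega$ has been constructed on $\{t\le T\}$ with $w-\Omega=o(1)$ there, and that the first bound in (iii) holds. Suppose also:

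> **(Entry)** There is $r_n\to0$ with $r_n/\varepsilon\to\infty$ such that, if $x_n$ stays away from $A_{j+1}$, every fast limit at $(x_n,T(x_n)+r_n)$ is the constant $h_j(\lim\Omega(x_n,T(x_n)))$.

For $j=0$, any such $r_n$ works. Indeed, on the box $|x-x_n|\le\sqrt{r_n}$, $0\le t\le2r_n$, we have $w=\bar w+o(1)$. We then apply (E1) with the constants $h_0(\bar w)\pm\eta$.

**Step 0: definition of the next switching time.** Extend $\Omega$ provisionally to $t>T$ by $\Omega_t=g_j(\Omega)$. If $j$ is odd, stop it when it reaches $w_F$, at a time $T^+(x)$. Then $T^+$ is Lipschitz and $T^+-T$ is bounded below by a positive constant. The extension is Lipschitz because $g_j$ is decreasing.

Let $0<\kappa\le\frac14\min(c_*,1/K)$. For $x\notin A_{j+1}$, let $T^-(x)$ be the first time $t\ge T(x)$ with $c_j(\Omega)\ge2\kappa$. This inequality persists at later times. Put $T^-=0$ on $A_{j+1}$. By the definition of a pattern, $T^-$ vanishes in a fixed neighbourhood of $A_{j+1}$.

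On the part of $[0,w_F]$ where $c_j\le c_*/2$, the function $|g_j|$ is bounded below. So $T$, $T^-$ and, for odd $j$, $T^+$ have a common Lipschitz constant $B$ that is *independent of $\kappa$*. Fix $\kappa$ with $2\kappa<1/B$, apply Lemma 1 with $\kappa'=\kappa/2$, and put $\Lambda=4/\kappa$.

Let $\Sigma$ be the set of seeds $(y,s)$ for phase $j+1$ with $s\ge\max(T(y)+r_n,T^-(y))$. Let $F$ be $A_{j+1}\times\{0\}$, together with the graph of $T^+$ if $j$ is odd. For a set $X$, put
$$E_X(x)=\inf\{s+\Lambda|x-y|:(y,s)\in X\},$$
and let $E=\min(E_\Sigma,E_F)$. Then $E\ge T^-$, and $E$ is either $\Lambda$-Lipschitz or identically $+\infty$.

**Step 1: the solution stays on its branch before $E$.** Fix $\sigma>0$ and $N_n\to\infty$. Let
$$\mathcal D=\big\{T+r_n\le t\le\max\big(T^-,\ \min(E_\Sigma-\varepsilon N_n,\ E_F-\sigma)\big)\big\}.$$
We claim that
$$|u-h_j(\Omega)|+|w-\Omega|\to0\quad\text{uniformly on }\mathcal D. \tag{4}$$

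On $\mathcal D$, the point $x$ stays away from $A_{j+1}$ and $h_j(\Omega)$ stays away from $p_j$. Choose a closed half-line $J$ in the interior of $J_j$ that contains a fixed neighbourhood of these values of $h_j(\Omega)$. Let $t_n\le\infty$ be the infimum of the times of the points of $\mathcal D$ where $u\notin J$.

For $(x,t)\in\mathcal D$ with $t\le t_n$, apply Lemma 3(a) on the box
$$|x'-x|\le\sqrt\varepsilon,\qquad T(x)+r_n+\Lambda\sqrt\varepsilon\le t'\le t-\Lambda\sqrt\varepsilon.$$
Since $w$ and $\Omega$ are Lipschitz in time, we get $w-\Omega=o(1)$ at $(x,t)$. If the box is empty, then $t-T(x)=o(1)$ and the same holds by induction. The Lipschitz bounds extend this estimate to every $o(1)$-neighbourhood of $\mathcal D\cap\{t\le t_n+o(1)\}$.

Let $V$ be a fast limit at points $(x_n,s_n)\in\mathcal D$ with $s_n\le t_n+o(\varepsilon)$. It solves (2) with $\bar w=\lim\Omega(x_n,s_n)$. We show that $V\equiv h_j(\bar w)$. If $(s_n-T(x_n)-r_n)/\varepsilon$ is bounded, this is (Entry). Otherwise there are two cases.

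- Suppose $s_n\le T^-(x_n)$. Then $V\in J$ for $t<-B|x|$, and $c_j(\bar w)\le2\kappa<1/B$. Lemma 2(a) applies.
- Suppose $s_n>T^-(x_n)$. Then $V\in J$ for $t<-\Lambda|x|$, and $c_j(\bar w)\ge2\kappa$. If $V(t)\to h_{j+1}$ locally uniformly, then $(x_n,s_n+\varepsilon t)\in\Sigma$ for some fixed $t$ and large $n$. This contradicts $s_n\le E_\Sigma(x_n)-\varepsilon N_n$. So Lemma 2(b) applies.

If $t_n$ were finite along a subsequence, we could choose these points with $u\notin J$, contradicting $V\equiv h_j(\bar w)$. So $t_n=\infty$ for large $n$, and (4) follows. Since $\sigma$ is arbitrary and we may take $\varepsilon N_n\to0$,
$$|w-\Omega|\le o(1)+C(t-E)_+\quad\text{everywhere}. \tag{5}$$

**Step 2: no new excitation when $j=m$.** Now $F=\emptyset$. Suppose $\Sigma\ne\emptyset$, and let $s_*$ be the infimum of the times in $\Sigma$. By (5), $w\ge-o(1)>f(p_0)$ for $t\le s_*+\varepsilon$. So the constant $p_0$ is a supersolution on $\{T+r_n\le t\le s_*+\varepsilon\}$. By (Entry), it dominates $u$ on the lower boundary.

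Hence $u\le p_0$ in this region, which therefore contains no seed. This is a contradiction, so $E=\infty=T_{m+1}$.

**Step 3: switching occurs at $E$ when $j<m$.** Now $F\ne\emptyset$, so $E$ is finite. Put $T_{j+1}=E$, and keep $\Omega$ on $\{t\le E\}$. Let $\Gamma$ be the graph of $E$ over the closure of $\mathbb R\setminus A_{j+1}$.

On $\Gamma$ we have $c_j(\Omega)\ge2\kappa$. Outside $A_j$, the quantity $c_j(\Omega)$ is negative at time $T$, so $E-T$ is bounded below there. This gives (iii). By (5), $c_j(w)\ge\kappa$ in a fixed neighbourhood of $\Gamma$. So Lemma 1 applies to every seed within $o(1)$ of $\Gamma$.

*Claim A. If $(y_n,s_n)\in F$ is within $o(1)$ of $\Gamma$, then it is within $o(1)$ of a seed.*

For points of $A_{j+1}\times\{0\}$, this follows from the last closeness condition. So let $j$ be odd and $s_n=T^+(y_n)$, and suppose that a fixed neighbourhood contains no seed. Let $\rho_n\to0$ so slowly that $\varepsilon=o(\rho_n^3)$, and that $s_n-E(y_n)$ and the term $o(1)$ in (5) are $o(\rho_n)$.

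Within distance $2\rho_n$ of $(y_n,s_n)$, every fast limit $V$ solves (2) with $\bar w=w_F$. Then $v=p_1-V\ge0$ solves
$$v_t=v_{xx}+v^2(p_1-h_0-v).$$
By the hair-trigger effect [AW2], either $v\equiv0$ or $V\to h_0$ locally uniformly. The second alternative produces a seed. Hence $u\to p_1$ and $w_t\to g_1(w_F)>0$ uniformly in this neighbourhood.

It follows that $w\ge w_F+\frac14g_1(w_F)\rho_n$ on the box $|x-y_n|\le\rho_n^2$, $\rho_n/2\le t-s_n\le\rho_n$. On this box,
$$\varepsilon u_t-\varepsilon^2u_{xx}\le-\tfrac14g_1(w_F)\rho_n.$$
Integrating against a rescaled nonnegative test function gives $\rho_n\le C(\varepsilon/\rho_n+\varepsilon^2/\rho_n^4)$, which is false for large $n$.

*Claim B. Let $(x_n,E(x_n))\in\Gamma$ and $(y_n,s_n)\in\Sigma\cup F$ satisfy $s_n+\Lambda|x_n-y_n|\le E(x_n)+o(1)$. Then $x_n-y_n\to0$.*

Since $E$ is $\Lambda$-Lipschitz, $s_n=E(y_n)+o(1)$. If $y_n\in A_{j+1}$, take $z\in\partial A_{j+1}$ between $x_n$ and $y_n$. Then $E(x_n)\le\Lambda|x_n-z|$, which gives $s_n+|y_n-z|=o(1)$. So in all cases $(y_n,s_n)$ is within $o(1)$ of $\Gamma$, and by Claim A it is within $o(1)$ of a seed.

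Suppose $|x_n-y_n|\ge d$ for a small fixed $d>0$. Move a distance $d$ from $y_n$ towards $x_n$. Lemma 1 gives a seed there at time $s_n+2d/\kappa+o(1)$. It belongs to $\Sigma$, because $2/\kappa>B$. Using it in the infimum gives
$$E(x_n)\le E(x_n)-(\Lambda-2/\kappa)d+o(1),$$
a contradiction.

*Verification of (Entry) for $j+1$.* By the two claims, every point of $\Gamma$ is within $o(1)$ of a seed, uniformly. Take $r_n'\to0$ much larger than this distance and than $\delta_n$. Let $x_n$ stay away from $A_{j+2}$.

If $x_n\notin A_{j+1}$, or if $\operatorname{dist}(x_n,\partial A_{j+1})\to0$, there is a seed within $o(r_n')$ of $(x_n,E(x_n))$. For $x_n\in A_{j+1}$, it is supplied by the initial data. By Lemma 1, fast limits at $(x_n,E(x_n)+r_n')$ take values in $J_{j+1}$, and (E2) applies. In the remaining case, $x_n$ stays away from all initial interfaces, and we argue as for $j=0$.

*Verification of (iv) for $T_{j+1}$.* Under its hypotheses, $(x_n,E(x_n))$ stays away from $F$. By Claim B, $E_F(x_n)-E(x_n)$ is then bounded below by a positive constant. So is $E(x_n)-T(x_n)$. Thus $(x_n,E(x_n)-\varepsilon N_n)\in\mathcal D$ for small $\sigma$, and (4) gives the first assertion.

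For the second, choose $(y,s)\in\Sigma$ with $s+\Lambda|x_n-y|\le E(x_n)+\varepsilon$. By Claim B and Lemma 1, fast limits at $(x_n,E(x_n)+\varepsilon N_n)$ take values in $J_{j+1}$. Apply (E2).

This completes the induction. Statements (i) and (ii) follow from (5) and (4). ∎

**Corollary 4.** If in addition $\operatorname{dist}(x,A_m)\le d_n$ for all $x$, then for large $n$
$$\|(u,w)(t)\|\le Ce^{-\gamma(t-Cd_n)/2},\qquad C=C(m,K).$$

*Proof.* We have $T_m\le Cd_n$. By (ii), $u\le p_0/2$ on $\mathbb R$ for $t\ge Cd_n+1$. Apply Lemma 3(b) with $\rho\to\infty$. ∎

### Proof of Theorem 1

It suffices to prove the estimate for large $n$, with a constant depending only on $k$, along any sequence in which $\delta$ and $\varepsilon$ tend to $0$. Put
$$\theta_i(x)=e_i(\varepsilon x_i-x)/c_*,\qquad \omega=\sum_i\Theta(\theta_i),\qquad H=\sum_i\big(\mathbf 1_{\theta_i\ge0}+\mathbf 1_{\theta_i\ge\tau_B}\big),$$
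and $A_j=\{H\ge j\}$. Between pulses $i$ and $i+1$, the height is $2k-2(e_1+\dots+e_i)\le2k$. Outside the two outermost backs it equals $2k$.

For $k=1$, the two terms of $\omega$ have disjoint supports. For $k\ge2$, their overlap tends to zero. Hence $\omega\to0$ at the fronts and $\omega\to w_B$ at the backs. So this is a $(2k,K)$-pattern, with $K$ depending only on $k$.

By (F1), the data are $\delta_n$-close to it, for some $\delta_n\to0$ with $\varepsilon\le\delta_n^2$. Apply Corollary 4 with $d_n=\varepsilon(x_{2k}-x_1)+C$, and return to the original variables. ∎

## 5. Rigidity of the pulse

This section uses the variables of (1).

**Lemma 5.** For small $\eta>0$, let $Z$ be an entire solution of $Z_t=Z_{xx}+bZ$ with $b$ bounded and
$$|Z|\le C(1+|x|)(1+e^{\eta(t-x/c_*)}).$$

(a) If $b\le-\nu<0$, then $Z=0$. Here the smallness of $\eta$ depends on $\nu$.

(b) If $b=f'(\phi_i(t-x/c_*))$ and $Z(0,0)=0$, then $Z=0$.

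*Proof.* Work in $\xi=x-c_*t$, with the norm $\|\operatorname{sech}(2\eta\xi/c_*)Z\|_{L^2}$. This norm is $O(1+|t|)$.

In case (a), an energy estimate shows that the evolution contracts exponentially. In case (b), the unweighted generator has the simple eigenvalue $0$, with eigenfunction $\phi_i'$, and the rest of its spectrum lies in a half-plane $\operatorname{Re}\lambda\le-\alpha<0$ [He, §5.4]. The weight adds a relatively bounded perturbation of size $O(\eta)$. So the evolution contracts exponentially modulo $\phi_i'$.

Let the initial time tend to $-\infty$. In case (b), use also $\phi_i'(0)\ne0$. ∎

**Proposition 6.** In a pulse-like sequence, all but finitely many terms are translates of the fast pulse.

*Proof.* By (P2), $T',S'\to1/c_*$ uniformly. By (P1) and (P3), at a large fixed distance from the two graphs, $u$ lies in fixed half-lines on which $f'\le-\nu<0$.

Apply Lemma 3(b) ahead of $T$, with $t_0\to-\infty$ and a box of width proportional to $T-t$. For a small fixed $\eta$, this gives $|u|+|w|\le Ce^{\eta(t-T)}$. The same applies to the pulse, so
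$$|U'(s)|+\varepsilon^{-1}|W'(s)|\le C\min(1,e^{\eta s}).$$

Let $D=S-T-\tau$. Since $\varepsilon\|D\|\to0$, we can choose $\lambda=\lambda_n$ with $\varepsilon\lambda\to0$ and $\lambda/(\|D\|+|\log\varepsilon|)\to\infty$. The maximum principle for the equation of $U'$ gives $|U'(s)|\le C(\varepsilon+e^{-\eta s}+e^{-\eta(\tau-s)})$ on $[0,\tau]$. Together with (F1), this yields
$$|U'|\le C\varepsilon,\quad W'=\varepsilon(g_1(w_B)+o(1))\qquad\text{on }[\tau-2\lambda,\tau-\lambda/4]. \tag{6}$$

We compare the solution with the pulse, aligned either at the front or at the back:
$$(z_0,y_0)=(u,w)-(U,W)(t-T(x)),\qquad (z_1,y_1)=(u,w)-(U,W)(t-S(x)+\tau).$$
Both pairs satisfy $\partial_ty_i=\varepsilon(z_i-\gamma y_i)$. Define the finite quantities
$$Q_0=\|T'-1/c_\varepsilon\|+\sup e^{-\eta(t-T)}|z_0|,$$
$$Q_1=\varepsilon\|D\|+\|S'-1/c_\varepsilon\|+\sup_{t\ge S-\lambda}\frac{|z_1|}{1+e^{\eta(t-S)}}.$$
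Integration from $t=-\infty$ gives
$$|y_0|\le(\varepsilon/\eta)\,Q_0\,e^{\eta(t-T)}. \tag{7}$$

To take limits near a point $x_n$, we *freeze* $z_0$, replacing $T(x)$ by $T(x_n)+(x-x_n)/c_\varepsilon$. We freeze $z_1$ in the same way. A frozen difference is a difference of two solutions of (1), and it agrees with $z_i$ on the line $x=x_n$. Freezing changes the argument of $(U,W)$ by at most $Q_i|x-x_n|$. So all the limits below obey the growth bound of Lemma 5. They are attained in $C^1_{\rm loc}$, by parabolic estimates.

**Step 1: the front.** Suppose $Q_0>0$. Divide the frozen $z_0$ by $Q_0$, and centre it at any $(x_n,T(x_n))$. By (7), the forcing disappears in the limit, and Lemma 5(b) shows that the limit is $0$. Since
$$T'-1/c_\varepsilon=-(u_x+u_t/c_\varepsilon)/u_t$$
on the graph of $T$, we get $\|T'-1/c_\varepsilon\|=o(Q_0)$. We also get $z_0=o(Q_0)$ wherever $s=t-T$ is bounded.

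At points where $|s|\to\infty$ and $s\le\tau-\lambda/4$, divide instead by $Q_0e^{\eta s}$. The limit is $0$ by Lemma 5(a). Therefore, for large $n$,
$$Q_0\le2\sup_{s\ge\tau-\lambda/4}e^{-\eta s}|z_0|\le C\varepsilon^{-1}e^{-\eta(\tau-\lambda/4)}Q_1,$$
where we used $|z_0|\le|z_1|+C|D|$. In particular, $Q_1=0$ implies $Q_0=0$, which is the desired conclusion.

Assume from now on that $Q_1>0$ along a subsequence. The last estimate and (7) give
$$\|T'-1/c_\varepsilon\|=o(Q_1),\qquad |z_0|+|y_0|=o(Q_1)\ \text{ for }t\le S-\lambda/2. \tag{8}$$

**Step 2: the back.** By (6) and (8), $y_1=\varepsilon g_1(w_B)D+o(Q_1)$ at $t=S-\lambda$. Integrating forward and using $\varepsilon\lambda\to0$, we obtain
$$y_1=\varepsilon g_1(w_B)D(x)+o(Q_1)(1+e^{\eta(t-S)})\qquad\text{for }t\ge S-\lambda. \tag{9}$$
Also $|D'|\le2Q_1$. So the frozen $z_1$, divided by $Q_1$ and centred at $(x_n,S(x_n))$, converges along a subsequence to a solution of
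$$Z_t=Z_{xx}+f'(\phi_2)Z-\mu,\qquad Z(0,0)=0,\qquad \mu=g_1(w_B)\lim\frac{\varepsilon D(x_n)}{Q_1}.$$

Let $\Phi=\phi^{\bar w}(t-x/c_1(\bar w))$ be the right-moving front of (2) for $\bar w$ near $w_B$, with $\phi^{\bar w}(0)=u_I$. Its derivative $\partial_{\bar w}\Phi$ at $w_B$ solves the same problem with $\mu=1$, and is $O(1+|x|)$. Lemma 5(b) gives $Z=\mu\,\partial_{\bar w}\Phi$. Hence
$$\frac{S'(x_n)-1/c_\varepsilon}{Q_1}\to-\frac{(Z_x+Z_t/c_*)(0,0)}{\phi_2'(0)}=\mu\,(1/c_1)'(w_B).$$
Put $\alpha=-g_1(w_B)(1/c_1)'(w_B)>0$. With (8), we conclude that
$$D'=-\alpha\varepsilon D+o(Q_1)\quad\text{uniformly on }\mathbb R.$$
Since $D$ is bounded on $\mathbb R$, integration from $x=-\infty$ gives $\varepsilon\|D\|=o(Q_1)$. So $\mu=0$ in every such limit.

It follows that $\|S'-1/c_\varepsilon\|=o(Q_1)$, and that $z_1=o(Q_1)$ wherever $t-S$ is bounded. At points where $|t-S|\to\infty$ and $t\ge S-\lambda/2$, divide the frozen $z_1$ by $Q_1(1+e^{\eta(t-S)})$. The limit is $0$, by (9) and Lemma 5(a). Finally, for $S-\lambda\le t\le S-\lambda/2$, (6) and (8) give $|z_1|\le|z_0|+C\varepsilon|D|=o(Q_1)$.

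Thus $Q_1=o(Q_1)$, a contradiction. ∎

## 6. Proof of Theorem 2

It suffices to prove the conclusion for large $n$ along any sequence in which $\delta$ and $\varepsilon$ tend to $0$. On bounded time intervals, $(u,w)$ converges uniformly to $(v,0)$. Restart the solution at a time that tends to infinity slowly enough.

In case (a), the new data tend to $0$ uniformly. Corollary 4 with $m=0$ and $\omega=0$ applies.

In case (b), $v\to1$ locally uniformly, and $\limsup_{|x|\to\infty}|v(x,t)|\to0$ by comparison with the ODE. So in slow variables the new data are $\delta_n$-close, with $\delta_n\to0$ and $\varepsilon\le\delta_n^2$, to the pattern
$$m=2,\qquad \omega=0,\qquad A_1=\{0\},\qquad A_2=\emptyset.$$

Apply Theorem 3. Let $\Theta_1'=g_1(\Theta_1)$ with $\Theta_1(0)=0$, and define $\tau_F$ by $\Theta_1(\tau_F)=w_F$. Put $\Delta=T_2-T_1\le\tau_F$. Then $\Omega=0$ at $T_1$ and $\Omega=\Theta_1(\Delta)$ at $T_2$.

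We study $x\ge1$; the other side is symmetric. By (i), the constant $p_0$ is a supersolution. So (E1) gives $u\le p_0+o(1)$ for $x\ge1$ and $t\le1/8$. Hence $T_1\ge1/9$ there.

**Step 1: the layers are travelling fronts.** Fix $x_0\ge1$ and $j\in\{1,2\}$. If $j=2$, assume that $\Delta$ stays away from $\tau_F$ on $[x_0,\infty)$. By (ii) and (iv), there are fixed $\sigma,N$ such that, for $x\ge x_0$ and large $n$,
$$u(x,t)\in J_{j-1}\ \text{ for }T_{j-1}+\sigma\le t\le T_j-\varepsilon N,\qquad u(x,T_j+\varepsilon N)\in J_j.$$
On $\{y\ge x,\ t\ge T_{j-1}(y)+\sigma\}$, the function
$$p_{j-1}+(-1)^{j-1}\,2M\exp\Big(\frac{2(t-T_j(x))-(y-x)}{\varepsilon}+2N\Big)$$
is an upper barrier for $u(y,t)$ if $j=1$, and a lower barrier if $j=2$. Here we use $f'\le1$ and $f(p_0)<w<w_F$. Evaluating at $(y,T_j(y)+\varepsilon N)$ gives
$$T_j(y)-T_j(x)\ge(y-x)/2-C\varepsilon\qquad\text{for }y\ge x\ge x_0.$$

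Combine this with (iv) and the Lipschitz bound on $T_j$. For $x_n\ge x_0+1$, every fast limit at $(x_n,T_j(x_n))$ connects $h_j$ on the left to $h_{j-1}$ on the right, with a width bounded uniformly in time. Its recentred profiles form a precompact set in the supremum norm. On such a set, the Fife–McLeod convergence to travelling fronts [FM] is uniform. Starting at times tending to $-\infty$ shows that the limit is itself a travelling front.

Consequently $u(x,\cdot)$ crosses $u_I$ transversally at a $C^1$ time $\hat T_j=T_j+O(\varepsilon)$, and
$$\hat T_j'=1/c_{j-1}(\Omega(x,T_j))+o(1)\quad\text{uniformly for }x\ge x_0+1. \tag{10}$$
In particular, $\hat T_1'=1/c_*+o(1)$ for $x\ge2$.

**Step 2: the back catches up.** Fix $\tau'\in(\tau_B,\tau_F)$ and $c_*<\kappa'<\kappa<c_1(\Theta_1(\tau'))$. Suppose $x\ge2$ and $\Delta(x)\ge\tau'$. By (i), $c_1(w)\ge\kappa$ near $(x,T_2(x))$. By (ii), there are seeds for phase 2 within $o(1)$ of this point.

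For small fixed $d>0$, Lemma 1 and (ii) then give $T_2(x+d)\le T_2(x)+d/\kappa'+o(1)$. Hence
$$\Delta(x+d)\le\Delta(x)-d(1/c_*-1/\kappa')+o(1).$$
Since $\Delta$ is Lipschitz, it follows that $\Delta\le\tau'+Cd<\tau_F$ beyond some fixed $x_0$.

So (10) holds for $j=2$ as well. The difference $\hat\Delta=\hat T_2-\hat T_1$ satisfies
$$\hat\Delta'=\frac1{c_1(\Theta_1(\hat\Delta))}-\frac1{c_*}+o(1).$$
The main term is strictly decreasing in $\hat\Delta$ and vanishes at $\tau_B$. Therefore $\limsup_{x\to\infty}|\hat\Delta-\tau_B|\to0$ as $n\to\infty$.

**Step 3: convergence in shape.** Return to the variables of (1). For fixed $n$, consider the translates of the solution centred at $(x,\hat T_1(x))$, as $x\to\infty$. They are locally precompact, because $u_x$ is bounded and $w$ is an exponentially weighted time integral of $u$, up to a decaying term.

Choose one limit of these translates for each $n$. By Theorem 3 and Steps 1 and 2, the resulting sequence is pulse-like. Proposition 6 therefore shows that, for large $n$, every such limit is the fast pulse.

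Fix such an $n$, and let $X_+(t)$ and $-X_-(t)$ be the positions of the two fronts. They move apart at least linearly in $t$. For large $t$, we have $u\le p_0/2$ outside a bounded distance from them. By Lemma 3(b), $(u,w)\to0$ when both $t$ and the distance to the fronts tend to infinity. Hence
$$\|(u,w)(t)-P(x-X_+(t))-P(-x-X_-(t))\|\to0.$$

**Step 4: asymptotic phase.** Apply Lemma 3(b) on boxes of size proportional to $t$. It shows that $u$ and $w$, and hence $u_x$, decay exponentially on $[-1,1]$.

Let $\chi$ be smooth, with $\chi=0$ for $x\le-1$ and $\chi=1$ for $x\ge1$. Then $\chi\,(u,w)$ solves (1) up to a residual $O(e^{-b't})$ for some $b'>0$, and its distance to the translates of $P$ tends to $0$.

Choose $L$ with $Ce^{-bL}\le1/2$ in (F2). Apply (F2) and Gronwall's inequality on the intervals $[kL,(k+1)L]$, for large $k$. We obtain shifts $\xi_k$ such that $d_k=\|\chi\,(u,w)(kL)-P(\cdot-c_\varepsilon kL-\xi_k)\|$ satisfies
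$$d_{k+1}\le\tfrac12d_k+C'e^{-b'kL},\qquad|\xi_{k+1}-\xi_k|\le Cd_k.$$
So $d_k\to0$ and $\xi_k\to\xi_+$ exponentially. The same argument applies to $(1-\chi)(u,w)$. Adding the two results proves (b). ∎

## References

[A] S. Angenent, The zero set of a solution of a parabolic equation, *J. Reine Angew. Math.* 390 (1988).

[AW1] D. Aronson, H. Weinberger, Nonlinear diffusion in population genetics, combustion, and nerve pulse propagation, *Lecture Notes in Math.* 446 (1975).

[AW2] D. Aronson, H. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, *Adv. Math.* 30 (1978).

[C] G. Carpenter, A geometric approach to singular perturbation problems with applications to nerve impulse equations, *J. Differential Equations* 23 (1977).

[CG] X. Chen, C. Gao, Well-posedness of a free boundary problem in the limit of slow-diffusion fast-reaction systems, *J. Partial Differential Equations* 19 (2006).

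[CNW] Y.-Y. Chen, H. Ninomiya, C.-H. Wu, Global existence and uniqueness of solutions for one-dimensional reaction-interface systems, arXiv:2104.04971.

[CP] M. Courdurier, E. Paduro, Propagation failure in heterogeneous FitzHugh–Nagumo systems via coupled upper and lower solutions, arXiv:2609.14944.

[CRS] P. Carter, B. de Rijk, B. Sandstede, Stability of traveling pulses with oscillatory tails in the FitzHugh–Nagumo system, *J. Nonlinear Sci.* 26 (2016).

[E] J. Evans, Nerve axon equations I and III, *Indiana Univ. Math. J.* 21 and 22 (1972).

[FM] P. Fife, J. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, *Arch. Rational Mech. Anal.* 65 (1977).

[H] S. Hastings, On the existence of homoclinic and periodic orbits for the FitzHugh–Nagumo equations, *Quart. J. Math. Oxford* 27 (1976).

[He] D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840 (1981).

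[J] C. Jones, Stability of the travelling wave solution of the FitzHugh–Nagumo system, *Trans. Amer. Math. Soc.* 286 (1984).

[JKL] C. Jones, N. Kopell, R. Langer, Construction of the FitzHugh–Nagumo pulse using differential forms, *IMA Vol. Math. Appl.* 37 (1991).

[PRU] A. Pauthier, J. Rademacher, D. Ulbrich, Weak and strong interaction of excitation kinks in scalar parabolic equations, arXiv:2012.00309.

[RS] J. Rauch, J. Smoller, Qualitative theory of the FitzHugh–Nagumo equations, *Adv. Math.* 27 (1978).

[SS] P. Soravia, P. Souganidis, Phase-field theory for FitzHugh–Nagumo-type systems, *SIAM J. Math. Anal.* 27 (1996).

[SW] A. Scheel, J. D. Wright, Colliding dissipative pulses—the shooting manifold, *J. Differential Equations* 245 (2008).

[T] D. Terman, Threshold phenomena for a reaction-diffusion system, *J. Differential Equations* 47 (1983).

[W] J. D. Wright, Separating dissipative pulses: the exit manifold, *J. Dynam. Differential Equations* 21 (2009).

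[Y] E. Yanagida, Stability of fast travelling pulse solutions of the FitzHugh–Nagumo equations, *J. Math. Biol.* 22 (1985).

[Z] A. Zlatoš, Propagation of reactions in inhomogeneous media, *Comm. Pure Appl. Math.* 70 (2017).
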